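\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{Claim}{Claim}
\numberwithin{equation}{section}

\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cJ{{\mathcal J}}
\def\cS{{\mathcal S}}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}
\def\ba{{\mathbf a}}
\def\bb{{\mathbf b}}
\def\bc{{\mathbf c}}
\def\len{\operatorname{len}}
\def\supp{\operatorname{supp}}
\def\diag{\operatorname{diag}}
\def\htop{h_{\rm top}}

\begin{document}

\title{$C^\infty$ surface diffeomorphisms with positive entropy have pseudo-Anosov models}
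\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a two-dimensional version of the constant slope theorem of Parry and Milnor--Thurston. Specifically, every $C^\infty$ diffeomorphism of a closed surface with topological entropy $h>0$ is semiconjugate, by a map with connected fibers, to a measurable pseudo-Anosov homeomorphism with dilatation $e^h$. If the measure of maximal entropy is unique, as it is for transitive maps, the model carries a geodesic metric in which it is $e^h$-bi-Lipschitz. In that case the $n$-th iterate of a smooth curve has length $O(e^{nh})$, which removes the subexponential error from Yomdin's theorem.
\end{abstract}

\tableofcontents

\section{Introduction}

Pesin theory \cite{BP07} provides a stable and an unstable manifold through almost every point of a hyperbolic measure. Their size, their angle and their rate of expansion all vary from point to point. For $C^\infty$ surface diffeomorphisms, entropy restores some uniformity. Luo and Yang \cite{LuY24} showed that a lower bound on the entropy of an ergodic measure forces unstable manifolds of definite size on a set of definite measure. Buzzi, Crovisier and Sarig \cite{BCS25}, and then Burguet, Luo and Yang \cite{BLY25}, found Pesin blocks that are charged by all ergodic measures of nearly maximal entropy. We show that, for a measure of maximal entropy, the expansion becomes exactly uniform after passing to a topological factor.

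Throughout, $f$ is a $C^\infty$ diffeomorphism of a closed connected surface $M$. By the theorems of Oseledets and Ruelle, an ergodic measure $\mu$ with positive entropy has a splitting $E^u\oplus E^s$ with Lyapunov exponents
$$\lambda^+\ge h_\mu(f),\qquad \lambda^-\le -h_\mu(f).$$
The Pesin manifolds $W^u(p)$ and $W^s(p)$ of a typical point are injectively immersed $C^\infty$ lines.

In dimension one, Parry \cite{Par66} and Milnor and Thurston \cite{MT88} proved that a continuous piecewise monotone interval map with entropy $h>0$ has a monotone factor with slopes $\pm e^h$. On surfaces, the maps of constant slope are the pseudo-Anosov maps \cite{Thu88}. There are only countably many classical ones up to conjugacy, so a wider class is needed to model individual diffeomorphisms.

\medskip

The following definition is adapted from Boyland, de Carvalho and Hall \cite{BCH}. Let $\Sigma$ be a closed surface, possibly disconnected, and let $\nu$ be a non-atomic probability measure with full support. A \emph{line} is a continuous injection $\RR\to\Sigma$, taken up to isometries of $\RR$; thus it carries a length measure. A homeomorphism $F$ preserving $\nu$ is \emph{measurable pseudo-Anosov with dilatation $\lambda>1$} if there are two $F$-invariant families of lines, called unstable and stable, with these properties.
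\begin{itemize}
\item[(P1)] The lines of each family are pairwise disjoint and cover a set of full measure.
\item[(P2)] $F$ multiplies length by $\lambda$ on unstable lines and by $\lambda^{-1}$ on stable lines.
\item[(P3)] Countably many product sets cover a set of full measure.
\end{itemize}
Here a \emph{product set} is the intersection of a family of disjoint unstable arcs with a family of disjoint stable arcs, where each arc of the first family meets each arc of the second exactly once. We require that, on this set, sliding along either family preserves the length measure on the other, and that $\nu$ is the product of the two length measures.

A \emph{pseudo-Anosov model} of $(f,\mu)$ is a homeomorphism $F$ of a compact metrizable space $Y$, together with a continuous surjection $\pi:M\to Y$ satisfying $\pi\circ f=F\circ\pi$, such that:
\begin{itemize}
\item[(M1)] $Y$ is obtained from a closed surface $\Sigma$ by identifying finitely many points, and $F$ lifts to a homeomorphism of $\Sigma$;
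\item[(M2)] the fibers of $\pi$ are connected, and $\pi^{-1}(\pi(p))=\{p\}$ for $\mu$-almost every $p$;
\item[(M3)] the lift of $F$ is measurable pseudo-Anosov for $\nu=\pi_*\mu$, with dilatation $e^{h_\mu(f)}$, and its lines are the images of the Pesin manifolds of typical points.
\end{itemize}

\begin{theoremalph}\label{Thm:A}
Let $f$ be a $C^\infty$ diffeomorphism of a closed surface with $\htop(f)>0$. For every ergodic measure of maximal entropy $\mu$, the pair $(f,\mu)$ has a pseudo-Anosov model.
\end{theoremalph}

Such a measure exists by Newhouse's theorem \cite{New89}. By (M2), the model has the same topological entropy as $f$.

The search for a theorem of this kind goes back at least to de Carvalho \cite{dC05}. With Paternain \cite{dCP03}, he showed that collapsing the continua of zero entropy of a $C^{1+\alpha}$ surface diffeomorphism gives a homeomorphism of a generalized cactoid. That construction gives no invariant length or area. Constant slope models were known for certain basic sets \cite{BL98} and for maps built from tent maps \cite{BCH}. Semiconjugacies to classical pseudo-Anosov maps, and maximal measures of monotone factors, are studied in \cite{CRRU26} and \cite{CGLT26}.

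Theorem~\ref{Thm:A} has a version for each homoclinic class. Two hyperbolic ergodic measures are \emph{homoclinically related} if there are sets of positive measure, one for each, such that the unstable manifold of any point of either set meets the stable manifold of any point of the other transversally. Call $\mu$ \emph{locally maximal} if no measure homoclinically related to it has larger entropy. Every homoclinic class of positive entropy carries such a measure \cite{BCS22}.

\begin{theoremalph}\label{Thm:B}
Let $\mu$ be a locally maximal ergodic measure of $f$ with positive entropy. Then $(f,\mu)$ has a pseudo-Anosov model. If $\mu$ is mixing, then $\Sigma$ is connected and the lines can be taken to be dense.
\end{theoremalph}

Theorem~\ref{Thm:A} is a special case. In (M3), lengths are defined only along the lines. The next theorem extends them to a metric on the whole model.

\begin{theoremalph}\label{Thm:C}
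Suppose that $h=\htop(f)>0$ and that $f$ has a unique measure of maximal entropy $\mu$. Then $(f,\mu)$ has a pseudo-Anosov model with a geodesic metric $d$ such that:
\begin{enumerate}
\item $F$ and $F^{-1}$ are $e^h$-Lipschitz, and $\pi$ is H\"older continuous;
\item the length measures on the lines are those induced by $d$;
\item up to a bounded factor, $d(\pi(p),\pi(p'))$ equals
$$\inf_\gamma\ \limsup_{n\to\infty}\ e^{-nh}\big(\len(f^n\gamma)+\len(f^{-n}\gamma)\big),$$
where $\gamma$ runs over the piecewise smooth paths from $p$ to $p'$.
\end{enumerate}
\end{theoremalph}

Here $\len$ is Riemannian length, and smooth paths are $C^\infty$ immersions of compact intervals. Uniqueness holds for every transitive $f$ with positive entropy \cite{BCS22}, and for the standard map with large parameter \cite{Oba21}.

Theorem~\ref{Thm:C} needs an exact form of Yomdin's theorem. Yomdin \cite{Yom87} proved that $\len(f^n\gamma)\le e^{nh+o(n)}$, and Kozlovski \cite{Koz98} proved that $\int\|Df^n\|=e^{nh+o(n)}$. We write $\asymp$ for equality up to factors that are bounded in $n$.

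\begin{theoremalph}\label{Thm:D}
Under the assumptions of Theorem~\ref{Thm:C}, there is $\delta>0$ such that every smooth path $\gamma$ satisfies
$$\text{either}\quad \len(f^n\gamma)\asymp e^{nh}\qquad\text{or}\quad \len(f^n\gamma)=O(e^{n(h-\delta)}).$$
Moreover, $\int_M\|Df^n\|\,{\rm dvol}\asymp e^{nh}$.
\end{theoremalph}

Some assumption like uniqueness is needed here, since a transverse connection between two horseshoes of entropy $h$ produces growth of order $ne^{nh}$. We do not know whether the first two items of Theorem~\ref{Thm:C} hold without uniqueness. We also do not construct a conformal structure on the model.

The proofs use two tools. The first is a rectangle whose first return map is a full shift. It is built from Katok's hyperbolic returns \cite{Kat80} by a saturation procedure inspired by Climenhaga, Luzzatto and Pesin \cite{CLP22}, and it carries transverse measures of Margulis type \cite{Mar70}. The second is Burguet's reparametrization lemma \cite{Bur24P}. As in \cite{BCS22I,Bur24P,LuY24}, it shows that a curve creates almost no entropy while it stays short. Theorems~\ref{Thm:C} and~\ref{Thm:D} rest on Theorem~\ref{Thm:cover}, whose proof comes last.

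\section{The Markov rectangle}\label{Sec:rect}

From now on $\mu$ is as in Theorem~\ref{Thm:B} and $h=h_\mu(f)$. A point is \emph{typical} if it lies in an invariant set of full measure, which we shrink finitely many times. Each statement has a mirror statement for $f^{-1}$, which we use without further comment.

Put $\kappa=h/1000$. An orbit segment $(p,n)=(p,fp,\dots,f^np)$ is \emph{forward $(L,\kappa)$-regular} if
\begin{equation}\label{e.reg}
\big|\log\|A\|-k\lambda^+\big|\le L+\kappa k,\qquad \big|\log\|A^{-1}\|^{-1}-k\lambda^-\big|\le L+\kappa k
\end{equation}
for $A=D_pf^k$ and all $0\le k\le n$. It is \emph{backward $(L,\kappa)$-regular} if the same holds for $A=D_{f^{n-k}p}f^k$. Let $P_L$ be the set of points $p$ such that all segments starting at $p$ are forward $(L,\kappa)$-regular and all segments ending at $p$ are backward $(L,\kappa)$-regular.

Almost every point lies in some $P_L$. So we can fix $L_0$ and a typical non-periodic point $p_*\in P_{L_0}$ whose neighborhoods all meet $P_{L_0}$ in positive measure. Take coordinates $(x,y)$ centered at $p_*$, with $E^u(p_*)$ horizontal and $E^s(p_*)$ vertical. Modify the Riemannian metric so that it is Euclidean in these coordinates near $p_*$; this only changes constants, including $L_0$. For small $R>0$, put
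$$L=L_0+1,\qquad Q_t=[-tR,tR]^2,\qquad Q=Q_1,\qquad B=P_L\cap Q_{1/10}.$$
Then $\mu(B)>0$.

A \emph{return} is a segment $(p,n)$ with $n\ge1$ and $p,f^np\in Q$. The least duration $T$ of a return tends to infinity as $R\to0$. A return is \emph{regular} if it is forward and backward $(L+2,2\kappa)$-regular, $|x(p)|\le R/2$ and $|y(f^np)|\le R/2$. A \emph{branch} $w$ of duration $|w|=n$ is a connected component of $Q\cap f^{-n}Q$ containing the initial point of a regular return $(p,n)$. The returns $(p',n)$ with $p'\in w$ are said to belong to $w$. There are countably many branches.

The next lemma is a form of Katok's closing argument. It is proved in Appendix~\ref{Sec:app}.

\begin{Lemma}\label{Lem:branch}
There is $C>0$ such that, for all small $R$, every branch $w$ of duration $n$ has the following properties.
\begin{enumerate}
\item There are $C^1$ functions $\Xi,H:Q\to[-0.6R,0.6R]$ such that
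$$w=\{(\Xi(x,y),y):(x,y)\in Q\},\qquad f^n(\Xi(x,y),y)=(x,H(x,y)).$$
Their partial derivatives are bounded by $1/100$, and $|\partial_x\Xi|,|\partial_yH|\le Ce^{-hn/2}$.
\item $f^k(w)$ has diameter at most $CRe^{-h\min(k,n-k)/2}$ for $0\le k\le n$.
\item For $p,p'\in w$ and $0\le k\le n$, the corresponding singular values of $D_pf^k$ and $D_{p'}f^k$ differ by a factor at most $e$.
\item If $p\in w$ and $v$ has slope at most $1$, then $D_pf^nv$ has slope at most $1$, and $|D_pf^kv|\ge C^{-1}\|D_pf^k\|\,|v|$ for $0\le k\le n$.
\end{enumerate}
Moreover, $E^u(p)$ has slope less than $1/10$ at typical points $p\in P_L\cap Q$.
\end{Lemma}

For branches $w_1,\dots,w_k$, let $w_1\cdots w_k$ be the set of points whose orbits make successive returns belonging to these branches. Prescribe the initial $y$-coordinate and the final $x$-coordinate. By item 1, the intermediate points then solve a fixed point equation for a uniform contraction. So $w_1\cdots w_k$ is connected and realizes every such prescription. Consequently, \emph{if it meets a branch of the same total duration, it equals that branch.}

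A branch $w$ is a \emph{forward link} if it contains a point $p\in Q_{1/10}$ such that $(p,|w|)$ is forward $(L,\kappa)$-regular. A return is \emph{positive} if it is a concatenation of finitely many returns belonging to forward links. \emph{Backward links} and \emph{negative} returns are the mirror notions. Let $\cW$ be the set of branches all of whose returns are both positive and negative.

\begin{Lemma}\label{Lem:W}
If $R$ is small enough, the following hold.
\begin{enumerate}
\item A positive return is forward $(L+2,2\kappa)$-regular and starts in $\{|x|\le R/4\}$.
\item A return that is both positive and negative belongs to an element of $\cW$. In particular, $\cW$ is closed under concatenation.
\item Suppose that a return has both ends in $Q_{1/2}$, is an initial part of a positive return, and is a final part of a negative return. Then it belongs to an element of $\cW$.
\end{enumerate}
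\end{Lemma}

\begin{proof}
(1) By Lemma~\ref{Lem:branch}, every return in a forward link starts in $\{|x|\le R/4\}$ and is forward $(L+1,\kappa)$-regular. Suppose that the time $k$ falls in the $i$-th link, with $i\ge2$. By Lemma~\ref{Lem:branch}(4), the norm of $Df^k$ is the product of the norms of its $i$ pieces, up to a factor $C^{\pm i}$. The determinant is multiplicative. So the errors in \eqref{e.reg} are at most $\kappa k+iC'$, with $C'$ independent of $R$. Since $k\ge(i-1)T$, this is at most $2\kappa k$ for small $R$.

(2) By (1) and its mirror, the return is regular, so it belongs to a branch. This branch meets a concatenation of forward links and a concatenation of backward links. Hence it equals both.

(3) We show that the return is positive; negativity is the mirror statement. Cut the given positive return into links. If our return ends at a cutting time, we are done. Otherwise it ends strictly inside a link $l$, at a time $k$ after the start of $l$.

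The segment of duration $k$ just described is an initial part of a positive return and a final part of a negative one. By (1) it is regular, so it belongs to a branch $w$. Both $k$ and $|l|-k$ are return times, hence at least $T$. By Lemma~\ref{Lem:branch}(2), $f^k(l)$ has diameter $o(R)$. It meets $Q_{1/2}$, so it lies in $Q$. Thus the connected set $l$ lies in $Q\cap f^{-k}Q$ and meets $w$, which gives $l\subset w$. The point that makes $l$ a forward link therefore makes $w$ a forward link.
\end{proof}

Fix such an $R$. Let $\cA$ be the set of \emph{letters}: the elements of $\cW$ that are not concatenations of two elements of $\cW$. Every element of $\cW$ is a concatenation of letters. A \emph{coding} of an orbit over an interval of times is a decomposition of this interval into returns belonging to letters. The cutting times are called \emph{junctions}. At an interior junction, the orbit lies in $Q_{1/4}$.

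\begin{Lemma}\label{Lem:sync}
Each element of $\cW$ has a unique factorization into letters. Two codings of one orbit that both extend to $+\infty$ agree from some junction on. Two codings of one orbit over $\ZZ$ are equal.
\end{Lemma}

\begin{proof}
Let $t_0<t_1$ be consecutive junctions of one coding. Let $t$ be a junction of a second coding whose interval contains $[t_0,t_1]$. Suppose that the orbit lies in $Q_{1/2}$ at these three times. If $t_0<t<t_1$, then Lemma~\ref{Lem:W}(3) applies to both $[t_0,t]$ and $[t,t_1]$. The letter used on $[t_0,t_1]$ is then a concatenation, which is impossible.

Exchanging the two codings gives the last two assertions. For the first, apply the same argument to the return with parameter $(x,y)=(0,0)$, whose ends lie in $Q_{1/4}$.
\end{proof}

For a future $\ba=(a_0,a_1,\dots)$, the \emph{stable leaf} $S_\ba=\bigcap_ka_0\cdots a_k$ is the set of points whose forward orbit has coding $\ba$. It is a $1/100$-Lipschitz graph over $y\in[-R,R]$, contained in $\{|x|\le R/4\}$. By Lemma~\ref{Lem:sync}, distinct stable leaves are disjoint. By Lemma~\ref{Lem:branch}(2), their forward iterates shrink exponentially. So a stable leaf through a typical point $p$ is an arc of $W^s(p)$.

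The \emph{unstable leaves} $U_\bb$, for pasts $\bb=(\dots,b_{-2},b_{-1})$, are the mirror objects. Each $U_\bb$ meets each $S_\ba$ exactly once. Let $\Gamma\simeq\cA^\ZZ$ be the set of these intersection points.

\begin{Proposition}\label{Pro:Markov}
The first return map to $\Gamma$ is the shift, with return time $|a_0|$. Every orbit that visits $B$ infinitely often in both time directions meets $\Gamma$. Moreover,
$$\mu|_\Gamma=\mu(\Gamma)\,m^-\times m^+,$$
where $m^-$ and $m^+$ are the Bernoulli measures on pasts and futures with weights $e^{-h|a|}$, and $\int|a_0|\,{\rm d}m^+=1/\mu(\Gamma)<\infty$.
\end{Proposition}

\begin{proof}
The first assertion follows from Lemma~\ref{Lem:sync}. A return from $B$ to $B$ is regular, and its branch is both a forward and a backward link. This gives the second assertion, and hence $\mu(\Gamma)>0$. Let $m=\mu|_\Gamma/\mu(\Gamma)$. By the formulas of Kac and Abramov, $\int|a_0|\,{\rm d}m=1/\mu(\Gamma)$, and the shift has entropy $h_m=h\int|a_0|\,{\rm d}m$.

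Take a finite set of letters, and let $Z$ be the sum of $e^{-h|a|}$ over this set. The Bernoulli measure with weights $e^{-h|a|}/Z$ induces an ergodic measure of $f$, whose entropy exceeds $h$ if $Z>1$. This measure is hyperbolic by Lemma~\ref{Lem:W}(1). It is homoclinically related to $\mu$ because the leaves cross transversally. Hence $Z\le1$, and so $\sum_{a\in\cA}e^{-h|a|}\le1$. Now
$$h\int|a_0|\,{\rm d}m=h_m\le-\sum_am[a]\log m[a]\le h\int|a_0|\,{\rm d}m+\log\sum_ae^{-h|a|}.$$
Equality holds throughout. Therefore $m[a]=e^{-h|a|}$ and the coordinates are independent.
\end{proof}

The measures $m^\pm$ have no atoms, since $h>0$. The cylinder of $w\in\cW$ has measure $e^{-h|w|}$, so
\begin{equation}\label{e.count}
e^{-nh}\,\#\{w\in\cW:|w|=n\}=m^+\{n\text{ is a junction}\}\le1.
\end{equation}
Let $\cJ_n$ be the set of futures with a junction in $[n,n+K)$. Conditioning on the last junction before $n$ shows that the complement of $\cJ_n$ has measure at most $\sum_{j>K}m^+\{|a_0|\ge j\}$. Fix $K$ so that this sum is at most $1/2$. Then
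\begin{equation}\label{e.tight}
\liminf_{n\to\infty}m^+(A\cap\cJ_n)\ge \tfrac12m^+(A)
\end{equation}
for every cylinder $A$, by independence. By approximation, the same holds for every measurable set $A$.

\section{Yomdin--Burguet's reparametrization lemma}

Following Burguet \cite{Bur24P}, a $C^r$ curve $\sigma:[-1,1]\to M$ is \emph{bounded} if
$$\max_{2\le s\le r}\|D^s\sigma\|_{\sup}\le\tfrac16\|D\sigma\|_{\sup}\ne0,$$
the derivatives being computed in exponential charts. Its speed then varies by a factor at most $3/2$, and its direction stays within $\pi/6$ of a fixed one. Restrictions to subintervals are always reparametrized affinely by $[-1,1]$. The restriction of a bounded curve to a subinterval of relative length at most $1/100$ is bounded.

Let $\cC=\cC(r,\varepsilon)$ be the class of bounded curves with $\|D\sigma\|_{\sup}\le\varepsilon$. Every smooth path is a finite concatenation of curves in $\cC$.

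\begin{Lemma}[{\cite[Lemma 12]{Bur24P}; see also \cite[Section 3]{LuY24}}]\label{Lem:Bur}
For $r\ge2$ there is $C_r$ with the following property. Let $g$ be a $C^r$ diffeomorphism, let $\varepsilon$ be small enough in terms of $g$, and let $\sigma\in\cC(r,\varepsilon)$. For any integers $k$ and $k'$, the parameters $t$ with
$$\lceil\log\|D_{\sigma(t)}g\|\rceil=k,\qquad \lceil\log\|D_{\sigma(t)}g|_{\RR\sigma'(t)}\|\rceil=k'$$
are covered by at most $C_re^{(k-k')/(r-1)}$ intervals on which $g\circ\sigma$ is bounded.
\end{Lemma}

\begin{Lemma}\label{Lem:tree}
For every $\eta>0$ there are integers $r$ and $q$ such that the following holds for $g=f^q$ and all small $\varepsilon$. For each $\sigma\in\cC(r,\varepsilon)$, the interval $[-1,1]$ is covered by a bounded number of intervals $J$, each labelled long or short, such that:
\begin{enumerate}
\item $J$ has relative length at most $1/100$, and $g\circ\sigma|_J\in\cC$;
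\item if $J$ is long, then $g\circ\sigma|_J$ has speed at least $\varepsilon/2$;
\item at most $e^{\eta q}$ of the intervals are short;
\item at most $e^{\eta q}$ of the arcs $g\sigma(J)$ meet any given ball of radius $\varepsilon$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\lambda_0=\log\max(\|Df\|_{\sup},\|Df^{-1}\|_{\sup})$. Summing Lemma~\ref{Lem:Bur} over $k$ and $k'$, we cover $[-1,1]$ by at most
$$D=C_r(2q\lambda_0+3)^2e^{(2q\lambda_0+1)/(r-1)}$$
intervals on which $g\circ\sigma$ is bounded. Choose $r$, and then $q$, so that $100D\le e^{\eta q}$.

Cut each resulting bounded curve $\tau$ into $\max(100,\lceil\|D\tau\|_{\sup}/\varepsilon\rceil)$ equal parts. Call these short if there are exactly $100$ of them, and long otherwise. Long parts have speed between $\varepsilon/2$ and $\varepsilon$. Since $\tau$ is almost straight, a ball of radius $\varepsilon$ meets at most $100$ of its parts.
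\end{proof}

Iterating the lemma gives the \emph{tree} of $\sigma$. Its \emph{nodes} of level $n$ are intervals $J$ covering $[-1,1]$, with $g^n\circ\sigma|_J\in\cC$. Let $J$ be a long node of level $n$. In the parametrization of $J$, the speed of $g^{n-k}\circ\sigma$ is at most $100^{-k}\varepsilon$. So every tangent line $E$ to $g^n\sigma(J)$ satisfies
\begin{equation}\label{e.pliss}
\|Dg^{-k}|_E\|\le2\cdot100^{-k},\qquad 0\le k\le n.
\end{equation}

\section{Choose constants and sets}

Let $\hat f$ be the lift of $f$ to the bundle $\hat M$ of tangent lines, and let $\hat\mu$ be the lift of $\mu$ to $E^u$. For $\hat p\in\hat M$ and a finite interval $I\subset\ZZ$, write $\delta_I(\hat p)=\frac1{\#I}\sum_{i\in I}\delta_{\hat f^i\hat p}$. Put $\beta=\mu(P_{L_0}\cap\operatorname{int}Q_{1/10})>0$.

\paragraph{Choose $\psi$.} For an integer $s\ge1$, define a continuous function on $\hat M$ by
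\begin{align*}
\psi(p,E)={}&\big|\tfrac1s\log\|D_pf^s\|-\lambda^+\big|+\big|\tfrac1s\log\|D_pf^s|_E\|-\lambda^+\big|\\
&+\big|\tfrac1s\log|\det D_pf^s|-\lambda^+-\lambda^-\big|.
\end{align*}
Fix $s$ so large that $\int\psi\,{\rm d}\hat\mu<\kappa\beta^2/100$. The norm of the derivative is submultiplicative and bounded below by the expansion of $E$. That expansion and the determinant are multiplicative. Hence, for $A=D_pf^k$ and any line $E$, both errors in \eqref{e.reg} are at most
\begin{equation}\label{e.psi}
\sum_{i=0}^{k-1}\psi(\hat f^i(p,E))+C_1s,
\end{equation}
where $C_1$ depends only on $f$.

\paragraph{Choose $O$.} Let $O\subset\hat M$ be the open set of pairs $(p,E)$ with the following properties: $p\in\operatorname{int}Q_{1/10}$; the slope of $E$ is less than $1/10$; and the inequalities defining $P_L$ hold strictly at $p$ for all $k\le2C_1s/\kappa$. Then $\hat\mu(O)\ge\beta$.

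\paragraph{Choose $\cV_0$.} Let $\cV_0$ be the open neighborhood of $\hat\mu$ consisting of the probability measures $\hat\nu$ with $\hat\nu(O)>\beta/2$ and $\int\psi\,{\rm d}\hat\nu<\kappa\beta^2/100$.

\begin{Lemma}\label{Lem:good}
Let $I\subset I'$ be intervals of integers, with $10/\beta\le\#I<\infty$. Suppose that $\delta_{I''}(\hat p)\in\cV_0$ for every finite interval $I''$ with $I\subset I''\subset I'$. Then there is $i\in I$ with $\hat f^i\hat p\in O$ such that every orbit segment with times in $I'$ that starts at $i$ is forward $(L,\kappa)$-regular, and every one that ends at $i$ is backward $(L,\kappa)$-regular.
\end{Lemma}

\begin{proof}
Let $n=\#I$. Discard the times $i$ for which $\psi$ has average larger than $\kappa/2$ on some interval $[i,i+k)\subset I$ or $[i-k,i)\subset I$. By the maximal inequality, there are at most $0.04\beta^2n$ of them. Discard also the times within $\beta n/10$ of an end of $I$. Fewer than $\beta n/2$ times have been discarded, so some remaining $i$ satisfies $\hat f^i\hat p\in O$.

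Consider an interval $[i,i+k)$ or $[i-k,i)$ in $I'$ that leaves $I$. Then $k\ge\beta n/10$, so its union with $I$ has length at most $11k/\beta$. By hypothesis, the sum of $\psi$ over it is at most $\kappa k/2$. Thus \eqref{e.psi} gives \eqref{e.reg} for $k>2C_1s/\kappa$. The definition of $O$ covers the smaller values of $k$.
\end{proof}

\begin{Corollary}\label{Cor:generic}
If $\delta_{[0,n)}(p,E)$ and $\delta_{[-n,0)}(p,E)$ both converge to $\hat\mu$, then the orbit of $p$ meets $\Gamma$.
\end{Corollary}

\begin{proof}
For large $n$, Lemma~\ref{Lem:good} applies with $I'=\ZZ$ and with $I=[n,2n)$ or $I=[-2n,-n)$. So the orbit visits $B$ infinitely often in both directions.
\end{proof}

\section{Transverse measures}

Let $\cS$ be the union of the stable leaves, and let $\gamma$ be a piecewise smooth path. If $E$ is a Borel set of parameters with $f^n\gamma(E)\subset\cS$ for some $n\in\ZZ$, put
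\begin{equation}\label{e.def}
\ell^u_\gamma(E)=e^{-nh}\int\#\{t\in E:f^n\gamma(t)\in S_\ba\}\,{\rm d}m^+(\ba).
\end{equation}
The integrand is measurable for the completion of $m^+$, since its superlevel sets are analytic.

The value does not depend on $n$. Indeed, suppose that $n'$ also works. By Lemma~\ref{Lem:sync}, $E$ splits into countably many pieces on which the two codings have the forms $w\bc$ and $w'\bc$, with $w,w'$ fixed and $n+|w|=n'+|w'|$. Prefixing $w$ multiplies $m^+$ by $e^{-h|w|}$. So on such a piece, both values equal the one given by the time $n+|w|$.

Thus $\ell^u_\gamma$ extends to a non-atomic measure, possibly infinite, carried by the parameters that $\gamma$ sends into $\bigcup_nf^{-n}\cS$. Let $\ell^u(\gamma)$ be its total mass. Define $\ell^s$ in the mirror way, by counting intersections with unstable leaves. Then
\begin{equation}\label{e.scale}
\ell^u(f\gamma)=e^h\ell^u(\gamma),\qquad \ell^s(f\gamma)=e^{-h}\ell^s(\gamma).
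\end{equation}

For $p\in Q$, define
$$\phi^u(p)=m^+\{\ba:S_\ba\text{ is to the left of }p\},\qquad \phi^s(p)=m^-\{\bb:U_\bb\text{ is below }p\}.$$
These functions are continuous. A path $\gamma$ in $Q$ from $p$ to $p'$ meets every leaf that separates its ends, so
\begin{equation}\label{e.cross}
\ell^u(\gamma)\ge|\phi^u(p)-\phi^u(p')|,\qquad \ell^s(\gamma)\ge|\phi^s(p)-\phi^s(p')|.
\end{equation}
The stable leaves are totally ordered and $m^+$ has no atoms. So, in any cylinder, almost every leaf has a positive measure of leaves of that cylinder on each side. The cylinders containing $\ba$ shrink to $S_\ba$. Hence
\begin{equation}\label{e.level}
\text{for almost every $\ba$, the leaf $S_\ba$ is a whole level set of $\phi^u$, with value in $(0,1)$.}
\end{equation}

Let $Q^\circ\subset Q_{1/4}$ be the open set on which $0<\phi^u<1$ and $0<\phi^s<1$. Collapse the boundary of $[0,1]^2$ to a point, obtaining a sphere. Define a continuous map $\Phi$ from $M$ to this sphere by letting $\Phi=(\phi^u,\phi^s)$ on $Q^\circ$ and sending $M\setminus Q^\circ$ to the collapsed point.

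\begin{Proposition}\label{Pro:lower}
There is $C>0$ such that every piecewise smooth path satisfies
$$\ell^u(\gamma)\le C\liminf_{n\to\infty}e^{-nh}\len(f^n\gamma).$$
In particular, $\ell^u$ vanishes on arcs of stable manifolds.
\end{Proposition}

\begin{proof}
Denote the lower limit by $G(\gamma)$. We first prove that
\begin{equation}\label{e.crofton}
\int\#\{t:\gamma(t)\in S_\ba\cap\operatorname{int}Q\}\,{\rm d}m^+(\ba)\le CG(\gamma).
\end{equation}
The function $\phi^u$ carries $m^+$ to Lebesgue measure. By Banach's indicatrix theorem, the left side is at most the total variation of $\phi^u\circ\gamma$ on $\gamma^{-1}(\operatorname{int}Q)$.

Consider finitely many non-overlapping subarcs $\gamma_i\subset Q$. Let $A_i$ be the set of futures whose leaves separate the ends of $\gamma_i$. Then $m^+(A_i)$ is the absolute increment of $\phi^u$ along $\gamma_i$. If $\ba\in A_i$, then every long enough prefix $w$ of $\ba$ also separates these ends, and so $f^{|w|}(\gamma_i\cap w)$ has length at least $2R$. Branches of equal duration are disjoint, and the cylinder of $w$ has measure $e^{-h|w|}$. So \eqref{e.tight} gives
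$$\liminf_{n\to\infty}\sum_{k=n}^{n+K-1}e^{-kh}\len(f^k\gamma_i)\ge R\,m^+(A_i).$$
Summing over $i$ proves \eqref{e.crofton}, since lengths at consecutive times are comparable.

Applying \eqref{e.crofton} to $f^n\gamma$ gives
$$\ell^u_\gamma\{t:f^n\gamma(t)\in\cS\cap\operatorname{int}Q\}\le CG(\gamma)\quad\text{for all }n.$$
By the law of large numbers, the orbit of $\ell^u_\gamma$-almost every point visits $\cS\cap\operatorname{int}Q$ with lower frequency at least $\mu(\Gamma)$. Average over $n$ and use Fatou's lemma.
\end{proof}

The next lemma is a measure-theoretic variant of the dynamical Sard lemma of \cite{BCS22}.

\begin{Lemma}\label{Lem:Sard}
A smooth path is transverse to $S_\ba$ for $m^+$-almost every $\ba$.
\end{Lemma}

\begin{proof}
Take the tree with $\eta=h/2$. Let $\varepsilon$ be so small that $f^k\sigma$ has diameter less than $R/2$ for all $\sigma\in\cC$ and $0\le k\le K$. After iterating to the first junction, it suffices to treat tangencies lying in $Q_{1/4}$, for a curve $\sigma\in\cC$.

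At a tangency with a typical stable manifold, the tangent vector of $\sigma$ is contracted in the future. By \eqref{e.pliss}, there is a level $l$ beyond which no node containing this parameter is long. Let $A_l$ be the set of futures whose leaves have such a tangency, for a given $l$. The corresponding parameters are covered by at most $C_le^{\eta qn}$ nodes of level $n$.

Suppose that $\ba\in A_l$ has a prefix $w$ with $qn\le|w|<qn+K$. Let $J$ be one of these nodes that contains its tangency parameter. The connected sets $\sigma(J)$ and $f^{|w|}\sigma(J)$ meet $Q_{1/4}$, so they lie in $Q$. Hence $\sigma(J)\subset w$, and $w$ is determined by $J$ and $|w|$. It follows that
$$m^+(A_l\cap\cJ_{qn})\le KC_le^{(\eta-h)qn}\longrightarrow0.$$
By \eqref{e.tight}, $A_l$ is null.
\end{proof}

\begin{Proposition}\label{Pro:mass}
For every Borel subset $E$ of $\bigcup_\bb U_\bb$,
$$\int\ell^u(E\cap U_\bb)\,{\rm d}m^-(\bb)=\mu(E)/\mu(\Gamma).$$
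Consequently, for almost every $p$, the measure $\ell^u$ is finite on compact arcs of $W^u(p)$, and it gives zero mass to any prescribed $\mu$-null set.
\end{Proposition}

\begin{proof}
Let $U_\bb$ be a leaf through a typical point. By Lemma~\ref{Lem:Sard} applied to its iterates, $\ell^u$-almost every $c\in U_\bb$ is a transverse intersection with the stable manifold of a typical point.

By Pesin theory, the tangent line to $U_\bb$ at such a point $c$ has exponent $\lambda^+$ in both time directions. The forward and backward empirical measures of $c$ converge to $\mu$. The only invariant lift of $\mu$ with exponent $\lambda^+$ is $\hat\mu$. So Corollary~\ref{Cor:generic} shows that the orbit of $c$ meets $\Gamma$. We may therefore assume that $E\subset\bigcup_kf^k\Gamma$.

By Lemma~\ref{Lem:sync}, $E$ is then covered by the countably many sets
$$E_w=\{c\in\textstyle\bigcup_{\bc}U_{\bc w}:f^{-|w|}c\in\Gamma\},\qquad w\in\cW.$$
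So assume that $E\subset E_w$, and put $k=|w|$. The factor $e^{-kh}$ from $m^-$ cancels the factor $e^{kh}$ from \eqref{e.scale}. Also, $\ell^u$ equals $m^+$ on $U_\bc\cap\Gamma$. Thus the integral is
$$\int\ell^u(f^{-k}E\cap U_\bc)\,{\rm d}m^-(\bc)=(m^-\times m^+)(f^{-k}E)=\mu(E)/\mu(\Gamma).$$

Finally, a compact arc of a typical unstable manifold is mapped into an unstable leaf at all sufficiently remote backward junctions. This gives the last assertion.
\end{proof}

\section{Proof of Theorem~\ref{Thm:B}}\label{Sec:B}

Call an $f$-invariant upper semicontinuous decomposition of $M$ into continua \emph{admissible} if:
\begin{itemize}
\item[(D1)] $\Phi$ is constant on each element;
\item[(D2)] every smooth path with $\ell^u=\ell^s=0$ lies in one element.
\end{itemize}
Such a decomposition exists. Take the connected components of the level sets of the continuous map $p\mapsto(\Phi(f^np))_{n\in\ZZ}$. This decomposition is upper semicontinuous by the monotone--light factorization, and (D2) follows from \eqref{e.scale} and \eqref{e.cross}.

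Fix any admissible decomposition. Let $\pi:M\to Y$ be the quotient map, and let $F$ be the induced homeomorphism. We show that this is a pseudo-Anosov model.

\begin{Lemma}\label{Lem:fibers}
Let $p$ be typical. Then the fiber of $p$ is $\{p\}$. The fibers that meet $W^u(p)$ are the maximal subarcs of $W^u(p)$ with $\ell^u=0$, possibly reduced to points. Parametrized by $\ell^u$, the set $\pi(W^u(p))$ is a line.
\end{Lemma}

\begin{proof}
By (D1) and \eqref{e.level}, the fiber of a typical point of $\Gamma$ lies in both of its leaves, so it is a single point. By invariance, this holds for all typical points.

By recurrence, there are $\rho>0$ and arbitrarily large $n$ such that $f^{-n}p\in\Gamma$ and $\Phi(f^{-n}p)\in[\rho,1-\rho]^2$. Let $c\in W^u(p)$. For large such $n$, the point $f^{-n}c$ lies in $Q^\circ$ and on the unstable leaf of $f^{-n}p$. By (D1) and the mirror of \eqref{e.level}, its whole fiber lies on that leaf. Hence the fiber of $c$ is a point or a compact arc of $W^u(p)$.

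By Proposition~\ref{Pro:mass}, the fiber of $\ell^u$-almost every point of $W^u(p)$ is a single point. So a fiber that is an arc has $\ell^u=0$. Conversely, $\ell^s$ vanishes on $W^u(p)$, so (D2) puts every arc with $\ell^u=0$ in one fiber.

The measure $\ell^u$ on $W^u(p)$ is locally finite and non-atomic. For the times $n$ above, it gives mass at least $\rho e^{nh}$ to each side of $p$. So it parametrizes $\pi(W^u(p))$ continuously and injectively by $\RR$.
\end{proof}

\begin{Lemma}\label{Lem:support}
The measure $\nu=\pi_*\mu$ has full support in $Y$.
\end{Lemma}

\begin{proof}
Let $V\subset M$ be a nonempty open union of fibers. Some smooth path in $V$ has $\ell^u+\ell^s>0$. Otherwise, by (D2), a component of $V$ would be a single fiber. It would then be open and closed, whereas $\Phi$ is not constant.

Suppose, for instance, that $\ell^u>0$. Then the path meets the stable manifold of a typical point. The fiber of the intersection point is a point or a compact arc of this manifold, and it lies in $V$. A slightly larger arc still lies in $V$, and it has $\ell^s>0$ by Lemma~\ref{Lem:fibers}. By Proposition~\ref{Pro:mass}, this arc meets $\supp\mu$. Hence $\mu(V)>0$.
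\end{proof}

\begin{Lemma}\label{Lem:surface}
Property (M1) holds. The identified points lie on none of the lines.
\end{Lemma}

\begin{proof}
Let $Z$ be a finite union of fibers.

\begin{Claim}
$M\setminus Z$ has at most $1/\mu(\Gamma)$ components.
\end{Claim}

\begin{proof}[Proof of the claim]
By Lemma~\ref{Lem:fibers}, a fiber meets at most one typical unstable manifold, and this manifold contains only countably many leaves. So $Z$ avoids almost every unstable leaf, and likewise almost every stable leaf. Since all these leaves cross, almost all of $\Gamma$ lies in a single component of $M\setminus Z$. Applying this to $f^{-k}Z$ gives the same conclusion for each $f^k\Gamma$.

Every component is an open union of fibers, so it has positive measure by Lemma~\ref{Lem:support}. Therefore it contains almost all of some $f^k\Gamma$, and its measure is at least $\mu(\Gamma)$.
\end{proof}

Use \v Cech cohomology with coefficients in $\ZZ/2$. There is an exact sequence
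$$H^0(Z)\to H^1_c(M\setminus Z)\to H^1(M)\to H^1(Z)\to H^2_c(M\setminus Z).$$
The dimension of the last term is the number of components of $M\setminus Z$. So $\dim H^1(Z)$ is bounded independently of $Z$, and only finitely many fibers have $H^1\ne0$.

Now let $Z$ be the union of these exceptional fibers. It is $f$-invariant. By Lemma~\ref{Lem:fibers}, it meets no typical stable or unstable manifold. The exact sequence shows that $H^1_c(M\setminus Z)$ has finite dimension. Thus $M\setminus Z$ is a closed surface $\Sigma_0$ with finitely many points removed. Both $f$ and $\pi$ extend continuously to $\Sigma_0$.

Decompose $\Sigma_0$ into the added points and the non-exceptional fibers. We use the theorem of Moore and Roberts--Steenrod \cite{RS38}: an upper semicontinuous decomposition of a closed connected surface into at least two continua, all with $H^1=0$, has quotient homeomorphic to that surface. So the quotient $\Sigma$ of $\Sigma_0$ is a closed surface, and $f$ induces a homeomorphism of it. The natural map $\Sigma\to Y$ is onto, and it is injective away from the finitely many added points.
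\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:B}]
The lemmas above give (M1) and (M2), and show that $\nu$ is non-atomic with full support. As lines we take the images of the typical Pesin manifolds, with lengths $\mu(\Gamma)^{1/2}\ell^u$ and $\mu(\Gamma)^{1/2}\ell^s$. Property (P1) follows from Lemma~\ref{Lem:fibers}, and (P2) follows from \eqref{e.scale}.

For almost all $\bb$ and $\ba$, the arcs $U_\bb\cap Q^\circ$ and $S_\ba\cap Q^\circ$ are unions of fibers, by (D1) and \eqref{e.level}. So their images meet exactly once. On $\Gamma$, the measure $\ell^u$ is $m^+$ on each unstable leaf, and $\ell^s$ is $m^-$ on each stable leaf. By Proposition~\ref{Pro:Markov}, these images define a product set of positive measure. Its iterates are product sets, and they cover almost everything. This proves (P3).

Suppose that $\mu$ is mixing. The components of $\Sigma$ have positive measure and are permuted, so there is only one. By Proposition~\ref{Pro:Markov}, $(f,\mu)$ is isomorphic to a Markov chain. This chain is mixing, so it has trivial Pinsker algebra. By \cite[Theorem B]{LeY85}, every measurable union of unstable manifolds then has measure $0$ or $1$. Apply this to the union of the lines that meet a given open set of a countable basis. It follows that almost every unstable line is dense, and likewise almost every stable line.
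\end{proof}

\section{Cover the iterates of curves}

From now on, $h=\htop(f)$ and $\mu$ is the unique measure of maximal entropy.

\begin{Theorem}\label{Thm:cover}
There are a class $\cC=\cC(r,\varepsilon)$ and constants $C,\delta>0$ such that every $\sigma\in\cC$ satisfies:
\begin{enumerate}
\item $\len(f^n\sigma)\le Ce^{nh}$ for all $n\ge0$;
\item $\limsup_{n\to\infty}e^{-nh}\len(f^n\sigma)\le C\ell^u(\sigma)$;
\item if $\ell^u(\sigma)=0$, then $\len(f^n\sigma)=O(e^{n(h-\delta)})$.
\end{enumerate}
\end{Theorem}

Together with Proposition~\ref{Pro:lower}, item 1 gives $\sup_{\sigma\in\cC}\ell^u(\sigma)<\infty$.

\begin{proof}[Proof of Theorem~\ref{Thm:D}]
Cut $\gamma$ into curves of $\cC$. If $\ell^u(\gamma)>0$, use item 1 and Proposition~\ref{Pro:lower}. If $\ell^u(\gamma)=0$, use item 3.

For the integral, apply Fubini's theorem to the coordinate segments of finitely many charts. Item 1 gives the upper bound. Every horizontal segment across $Q$ has $\ell^u\ge1$. More precisely, it crosses every branch, so its $k$-th iterate has length at least $2R\,\#\{w\in\cW:|w|=k\}$. The lower bound now follows from \eqref{e.count} and \eqref{e.tight}.
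\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:C}]
Define a pseudo-metric on $M$ by
$$d(p,p')=\inf_\gamma\big(\ell^u(\gamma)+\ell^s(\gamma)\big),$$
where $\gamma$ runs over the piecewise smooth paths from $p$ to $p'$. By \eqref{e.scale}, $f$ and $f^{-1}$ are $e^h$-Lipschitz for $d$. Item 3 of the theorem follows from Proposition~\ref{Pro:lower} and Theorem~\ref{Thm:cover}(2).

Let $\sigma$ be a Riemannian geodesic segment of small length $\rho$. There is $c_1$ such that $f^k\circ\sigma$ has speed between $e^{-c_1k}\rho/2$ and $e^{c_1k}\rho$, and has derivatives of orders $2,\dots,r$ of size $O(e^{c_1k}\rho^2)$. Hence $f^k\circ\sigma\in\cC$ for $k=\lfloor c\log(1/\rho)\rfloor$, with some fixed $c>0$. Therefore
$$\ell^u(\sigma)=e^{-kh}\ell^u(f^k\sigma)\le C\rho^{ch}.$$
The same holds for $\ell^s$. So $d$ is H\"older continuous on $M\times M$.

The classes $\{d=0\}$ thus form an invariant upper semicontinuous decomposition. They are connected. Indeed, if $d(p,p')=0$, then a Hausdorff limit of minimizing paths is a continuum that joins $p$ to $p'$ and on which $d(p,\cdot)=0$.

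Property (D2) is clear. By \eqref{e.cross}, a path that starts at $p\in Q^\circ$ and has small $\ell^u+\ell^s$ stays in $Q^\circ$. Along such a path, $\Phi$ changes by at most $\ell^u+\ell^s$. This gives (D1). By Section~\ref{Sec:B}, the quotient $Y$ is a pseudo-Anosov model. It is a compact length space, hence geodesic.

It remains to prove item 2. The parametrization $\vartheta$ of an unstable line by $\ell^u$ is $1$-Lipschitz. By Proposition~\ref{Pro:mass}, almost every $t$ is a density point of one of the sets
$$E_k=\vartheta^{-1}\big(\pi f^k(\Gamma\cap Q^\circ)\big),\qquad k\in\ZZ,$$
and belongs to it. For $t'$ near $t$, an almost minimizing path between the corresponding points stays in $f^kQ^\circ$. So it meets every arc $f^kS_\ba$ that separates them. This gives
$$d(\vartheta(t),\vartheta(t'))\ge{\rm Leb}(E_k\cap[t,t'])=(1-o(1))|t-t'|.$$
Thus $\vartheta$ has metric speed $1$ almost everywhere, and it is a parametrization by arclength. Multiplying $d$ by $\mu(\Gamma)^{1/2}$ completes the proof.
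\end{proof}

\section{The proof of Theorem~\ref{Thm:cover}}

We use two results on entropy. First, metric entropy is upper semicontinuous \cite{New89}. Second, suppose that ergodic measures of a $C^\infty$ surface diffeomorphism converge to an ergodic measure of positive entropy, and that their entropies converge to its entropy. Then their Lyapunov exponents converge to its exponents \cite{BCS22I}.

Write $\hat\sigma(t)\in\hat M$ for the tangent line of $\sigma$ at $t$.

\begin{Proposition}\label{Pro:LD}
For every neighborhood $\cV$ of $\hat\mu$ there are $\eta\in(0,h/2)$, a tree as in Lemma~\ref{Lem:tree}, and $C>0$ with the following property. For all $\sigma\in\cC$ and $n\ge1$, the set
$$\{t:\delta_{[0,qn)}(\hat\sigma(t))\notin\cV\}$$
meets at most $Ce^{(h-\eta)qn}$ nodes of level $n$.
\end{Proposition}

\begin{proof}
We may assume that $\cV$ is a finite intersection of open half-spaces.

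\begin{Claim}
There is $\eta\in(0,h/10)$ such that $\cV$ contains every $\hat f$-invariant probability measure that projects to a measure of entropy at least $h-2\eta$ and gives mass at least $1-10\eta/h$ to the lines with positive exponent.
\end{Claim}

\begin{proof}[Proof of the claim]
Take such measures $\hat\nu_k$ with $\eta\to0$, converging to some $\hat\nu$. By semicontinuity and uniqueness, $\hat\nu$ projects to $\mu$.

Outside a set of mass tending to $0$, the ergodic components of the projection of $\hat\nu_k$ have entropy tending to $h$. So they tend to $\mu$, and their positive exponents tend to $\lambda^+$. Hence $\int\log\|Df|_E\|\,{\rm d}\hat\nu=\lambda^+$, which forces $\hat\nu=\hat\mu$.
\end{proof}

Fix this $\eta$ and a corresponding tree. By Lemma~\ref{Lem:tree}(4), at most $e^{\eta qn}$ nodes of level $n$ meet a given Bowen ball of radius $\varepsilon$ for $g$ over the times $1,\dots,n$. In particular, the number of nodes of level $n$ is at most $C_2e^{(h+2\eta)qn}$, uniformly in $\sigma$.

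Let $K_1$ be large. A level is \emph{idle} for a node if it lies in a run of at least $K_1$ consecutive levels at which the ancestors of the node are short. For large $n$, the set of idle levels of a node of level $n$ has at most $e^{\eta qn}$ possible values. Fix one such set, with $b$ elements. Use Lemma~\ref{Lem:tree}(3) on the idle runs, and the preceding bound between them. The number of nodes with this set of idle levels is at most
$$C_2^{\,n/K_1+1}\,e^{(h+2\eta)q(n-b)}\,e^{\eta qb}.$$
We may assume that $C_2^{1/K_1}\le e^{\eta q}$. Then at most $C_2e^{(h-6\eta)qn}$ nodes have more than $10\eta n/h$ idle levels.

Suppose that the proposition fails. Then, for arbitrarily large $n$, some curve has more than $e^{(h-\eta)qn}$ nodes of level $n$ that contain a parameter whose empirical measure lies outside one fixed half-space. Discard the nodes with too many idle levels. Choose such a parameter in each remaining node, and extract a maximal $(n,\varepsilon)$-separated set for $g$. It has at least $\frac12e^{(h-2\eta)qn}$ points.

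Average the empirical measures over this set, and pass to a limit $\hat\nu$. This measure is $\hat f$-invariant and lies outside the half-space. By the standard argument for the variational principle, its projection has entropy at least $h-2\eta$.

A level $j\le n-K_1$ that is not idle is followed by a long ancestor within $K_1$ levels. By \eqref{e.pliss}, the tangent line $E$ at level $j$ satisfies $\|Dg^{-k}|_E\|\le C_3100^{-k}$ for $k\le j$, where $C_3$ depends only on $g$ and $K_1$. These are closed conditions. So $\hat\nu$ gives mass at least $1-10\eta/h$ to the lines with positive exponent. This contradicts the claim.
\end{proof}

Apply Proposition~\ref{Pro:LD} to a neighborhood $\cV$ whose closure lies in $\cV_0$. Put $\Lambda=e^{qh}$ and $\theta=e^{-\eta q}$. For $\sigma\in\cC$, let $c_N(\sigma)$ be the least number of intervals $J$ covering $[-1,1]$ with $g^N\circ\sigma|_J\in\cC$. Define
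$$b_N(\sigma)=\Lambda^{-N}c_N(\sigma),\qquad B_N=\sup_{\sigma\in\cC}b_N(\sigma)<\infty.$$
Since $\len(g^N\sigma)\le2\varepsilon c_N(\sigma)$, it suffices to estimate $b_N(\sigma)$.

\begin{Proposition}\label{Pro:rec}
There is $C_0$ such that, for every large $n_0$, there is $C_4$ with the following property. If $n_1\ge n_0$, $N>2n_1$ and $\sigma\in\cC$, then
$$b_N(\sigma)\le C_0\sum_{n=n_1}^N\theta^nB_{N-n}+C_0\sum_{n=n_0}^N\theta^nb_{N-n}(\sigma)+\min\big\{C_4^{n_1},\ C_4\ell^u(\sigma)+C_4^{n_1}\Lambda^{-N}\big\}.$$
\end{Proposition}

\begin{proof}
Take an optimal cover at time $N-n_0$, and grow the trees of its curves for $n_0$ levels. Call a parameter $t$ \emph{good} if:
\begin{itemize}
\item[(i)] $\delta_{[0,qn)}(\hat\sigma(t))\in\cV$ for $n_1\le n\le N$;
\item[(ii)] $\delta_{[q(N-n),qN)}(\hat\sigma(t))\in\cV$ for $n_0\le n\le N$;
\item[(iii)] $t$ lies in a long node of one of these trees.
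\end{itemize}

We first count the intervals needed at time $N$ for the other parameters. If (i) fails at $n$, apply Proposition~\ref{Pro:LD} to $\sigma$, and then cover each node optimally. This uses at most $C\theta^n\Lambda^NB_{N-n}$ intervals. If (ii) fails at $n$, apply the proposition to each curve of an optimal cover at time $N-n$. This uses at most $C\theta^n\Lambda^Nb_{N-n}(\sigma)$ intervals. The failures of (iii) need at most $e^{\eta qn_0}c_{N-n_0}(\sigma)\le\theta^{n_0}\Lambda^Nb_{N-n_0}(\sigma)$ intervals. These counts give the two sums.

Now let $t$ be good. For large $n_0$, the memberships in (i) and (ii) hold with $\cV_0$ also for interval lengths that are not multiples of $q$. Apply Lemma~\ref{Lem:good} with $I'=[0,qN)$, once for $I=[0,qn_1)$ and once for $I=[q(N-n_0),qN)$. We obtain times $i<qn_1$ and $j\ge q(N-n_0)$ at which the lifted orbit lies in $O$. The segment between them is forward and backward $(L,\kappa)$-regular. So it belongs to a branch $w\in\cW$.

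Cut $[-1,1]$ into at most $C^{n_1}$ \emph{pieces}, so that for every $i<qn_1$ the curve $f^i\sigma$ has small diameter and turns by at most $1/100$ on each piece. On the piece containing $t$, the curve $f^i\sigma$ is a graph of slope at most $1/5$ that meets $Q_{1/10}$.

By Lemma~\ref{Lem:branch}, the parameters of this piece that $f^i\sigma$ sends into $w$ form an interval $I_*$. Its image $f^j\sigma(I_*)$ is a graph in $Q$ of slope at most $1$. This graph joins the two vertical sides of $Q$, unless $I_*$ contains an end of the piece. For a given piece and given $i,j$, there are at most two such exceptions.

Let $X$ be the number of distinct intervals $I_*$ obtained in this way. We bound it twice; constants may now depend on $n_0$. Counting the pieces, the times $i,j$ and the branches, \eqref{e.count} gives
$$X\le C^{n_1}\Lambda^N.$$
On the other hand, for fixed $j$, the non-exceptional intervals are components of $\{t:f^j\sigma(t)\in Q\}$, so they are disjoint. Each has $\ell^u_\sigma$-measure at least $e^{-jh}$. Therefore
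$$X\le C\Lambda^N\ell^u(\sigma)+C^{n_1}.$$

Finally, the good parameters are covered by the long nodes in (iii). At each of the $n_0$ levels, choose a subfamily of these nodes with the same union and with multiplicity at most $2$. At the corresponding time, the image of each node has length at least $\varepsilon$. The image of each $I_*$ has bounded length, since this time is within $qn_0$ of $j$. So each $I_*$ meets a bounded number of chosen nodes. Each of them needs a bounded number of intervals at time $N$. Thus the good parameters need at most $CX$ intervals.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:cover}]
Fix $n_0$ so large that $C_0\sum_{n\ge n_0}\theta^n\le1/4$. Taking $n_1=n_0$ in Proposition~\ref{Pro:rec} gives
$$B_N\le\tfrac12\max_{n<N}B_n+C_4^{n_0}.$$
So the sequence $B_N$ is bounded, which proves item 1.

Let $\bar b=\limsup_Nb_N(\sigma)<\infty$. Letting $N\to\infty$ with $n_1$ fixed gives
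$$\bar b\le C\theta^{n_1}+\bar b/4+C_4\ell^u(\sigma).$$
Letting $n_1\to\infty$ proves item 2.

If $\ell^u(\sigma)=0$, take $n_1=\lfloor cN\rfloor$, where $0<c<1/2$ and $C_4^c<\Lambda$. For some $\theta_1<1$ independent of $\sigma$, we get
$$b_N(\sigma)\le C\theta_1^N+C_0\sum_{n=n_0}^N\theta^nb_{N-n}(\sigma).$$
Increase $\theta_1<1$ so that $C_0\sum_{n\ge n_0}(\theta/\theta_1)^n\le1/2$. By induction, $b_N(\sigma)=O(\theta_1^N)$. This proves item 3.
\end{proof}

\appendix

\section{Hyperbolic branches}\label{Sec:app}

We prove Lemma~\ref{Lem:branch}. The constants $C$ do not depend on $R$ or on the branch, and $o(1)$ tends to $0$ with $R$, uniformly in the branch. Let $(p,n)$ be a regular return belonging to $w$. Put $A_k=D_pf^k$ and $m_k=\min(k,n-k)$.

\paragraph{Linear estimates.} Let $\alpha_k^+\ge\alpha_k^-$ be the singular values of $A_k$, and let $e_k$ be a most contracted unit vector. Put $e^s=e_n$, and let $e^u$ be a unit vector orthogonal to it. Write $\Lambda^u_k=|A_ke^u|$ and $\Lambda^s_k=|A_ke^s|$. We have
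$$\alpha_k^+\sin\angle(e_k,e_{k+1})\le|A_ke_{k+1}|\le C\alpha_{k+1}^-.$$
Summing, we get
\begin{equation}\label{e.angle}
\angle(e_k,e^s)\le Ce^{-(\lambda^+-\lambda^--4\kappa)k}.
\end{equation}
Hence $\alpha_k^-\le\Lambda_k^s\le Ce^{(\lambda^-+6\kappa)k}$. Comparing areas gives
$$\alpha^+_k\alpha_k^-/\Lambda^s_k\le\Lambda^u_k\le\alpha_k^+,\qquad \sin\angle(A_ke^u,A_ke^s)\ge\alpha_k^-/\Lambda_k^s\ge C^{-1}e^{-8\kappa k}.$$
In particular, $\log\Lambda^u_k-k\lambda^+$ and $\log\Lambda^s_k-k\lambda^-$ are at most $C+10\kappa k$ in absolute value.

The vectors $A_ne^u$ and $A_ne^s$ are singular vectors of $A_n^{-1}$, so the mirror estimates hold from the other end. Combining the two, we find that the sine above is at least $C^{-1}e^{-8\kappa m_k}$, and that for $j\le k$,
\begin{equation}\label{e.green}
\max\big(\Lambda^u_j/\Lambda^u_k,\ \Lambda^s_k/\Lambda^s_j\big)\le Ce^{-0.9h(k-j)+20\kappa\min(m_j,m_k)}.
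\end{equation}

The estimate \eqref{e.angle} also holds at $p_*$. For a fixed large $k$, the direction $e_k$ depends continuously on the base point near $p_*$. Since $n\ge T\to\infty$, it follows that $e^s$ is within $o(1)$ of the vertical. In the same way, $A_ne^u$ is within $o(1)$ of the horizontal, and so is $E^u$ at typical points of $P_L\cap Q$.

\paragraph{Orbits.} For $0<k<n$, use the exponential chart at $f^kp$, with the unit vectors along $A_ke^u$ and $A_ke^s$ as basis. For $k=0$ and $k=n$, use translates of the coordinates $(x,y)$, with suitable signs. In these charts $f$ takes the form $z\mapsto D_kz+\rho_k(z)$, where
$$D_k=\diag\big(\Lambda^u_{k+1}/\Lambda^u_k,\ \Lambda^s_{k+1}/\Lambda^s_k\big),\qquad \rho_k(0)=0.$$
We have $\|D\rho_k(z)\|\le Ce^{8\kappa m_k}|z|$, with an additional term $o(1)$ when $k=0$ or $k=n-1$.

Given $(x,y)\in Q$, we seek an orbit $z_k=(z_k^u,z_k^s)$ with initial ordinate $y$ and final abscissa $x$. This prescribes $z_0^s$ and $z_n^u$, both of size at most $2R$. The orbit equations become
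\begin{align*}
z_k^s&=\frac{\Lambda_k^s}{\Lambda^s_0}z_0^s+\sum_{j<k}\frac{\Lambda^s_k}{\Lambda^s_{j+1}}\rho_j^s(z_j),&
z_k^u&=\frac{\Lambda^u_k}{\Lambda^u_n}z^u_n-\sum_{k\le j<n}\frac{\Lambda^u_k}{\Lambda^u_{j+1}}\rho_j^u(z_j).
\end{align*}
Use the norm $\|z\|=\max_ke^{hm_k/2}|z_k|$. The linear terms have norm at most $C'R$. On the ball $\|z\|\le2C'R$, we have $\|D\rho_j\|\le\eta_j$ with $\eta_j=o(1)e^{-0.4hm_j}$. Thus
\begin{equation}\label{e.sum}
\sum_je^{40\kappa m_j}\eta_j=o(1).
\end{equation}
By \eqref{e.green}, \eqref{e.sum} and the inequality $|m_k-m_j|\le|k-j|$, the right sides define a contraction of this ball. Its fixed point depends continuously on $(x,y)$. This defines $\Xi$ and $H$, and gives the bound in item 2.

\paragraph{Derivatives.} Let $G_k$ be the derivative of $f^k$ along such an orbit, read in the charts. Put $D_{j,k}=D_{k-1}\cdots D_j$. Then
$$G_k=D_{0,k}+\sum_{j<k}D_{j+1,k}\,D\rho_j(z_j)\,G_j.$$
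By \eqref{e.green}, $\|D_{j+1,k}\|\le Ce^{40\kappa m_j}\Lambda^u_k/\Lambda^u_j$. So \eqref{e.sum} and Gronwall's inequality give
\begin{equation}\label{e.G}
G_k=\Lambda^u_k\big(\diag(1,\Lambda^s_k/\Lambda^u_k)+o(1)\big).
\end{equation}
The basis vectors have unit length and $\Lambda^u_k\le\|A_k\|$. Hence the Riemannian norm of $Df^k$ along the orbit is $(1+o(1))\|A_k\|$. The distances in item 2 have sum $O(R)$, so the determinants also agree up to a factor $1+o(1)$. This proves item 3. Item 4 follows from \eqref{e.G}, since $\Lambda^s_k/\Lambda^u_k\le Ce^{-hk}$; for bounded $k$ the required inequality is trivial.

Write $G_n=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. Since $a\ne0$, the map $p'\mapsto(x(f^np'),y(p'))$ is a local diffeomorphism at the points constructed. So $\Xi$ and $H$ are $C^1$, and
$$|\partial_x\Xi|=|1/a|,\qquad |\partial_y\Xi|=|b/a|,\qquad |\partial_xH|=|c/a|,\qquad |\partial_yH|=|\det G_n/a|.$$
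By \eqref{e.G} and the determinant estimate, these satisfy the bounds in item 1. The family contains the orbit of $p$, so $|\Xi|,|H|\le R/2+4R/100$.

Finally, the set of initial points is compact and connected. It is relatively open in $Q\cap f^{-n}Q$, by the local diffeomorphism property. It is therefore the component $w$. \qed

\begin{thebibliography}{99}

\bibitem{BP07} L. Barreira and Y. Pesin, \emph{Nonuniform hyperbolicity}, Cambridge University Press, 2007.

\bibitem{BL98} C. Bonatti and R. Langevin, with E. Jeandenans, \emph{Diff\'eomorphismes de Smale des surfaces}, Ast\'erisque 250 (1998).

\bibitem{BCH} P. Boyland, A. de Carvalho and T. Hall, \emph{Unimodal measurable pseudo-Anosov maps}, and \emph{The dynamics of measurable pseudo-Anosov maps}, arXiv preprints.

\bibitem{Bur24P} D. Burguet, Maximal measure and entropic continuity of Lyapunov exponents for $C^r$ surface diffeomorphisms with large entropy, \emph{Ann. Henri Poincar\'e} 25 (2024).

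\bibitem{BLY25} D. Burguet, C. Luo and D. Yang, Effective SPR property for surface diffeomorphisms and three-dimensional vector fields, arXiv:2512.03515.

\bibitem{BCS22} J. Buzzi, S. Crovisier and O. Sarig, Measures of maximal entropy for surface diffeomorphisms, \emph{Ann. of Math.} 195 (2022).

\bibitem{BCS22I} J. Buzzi, S. Crovisier and O. Sarig, Continuity properties of Lyapunov exponents for surface diffeomorphisms, \emph{Invent. Math.} 230 (2022).

\bibitem{BCS25} J. Buzzi, S. Crovisier and O. Sarig, Strong positive recurrence and exponential mixing for diffeomorphisms, arXiv preprint, 2025.

\bibitem{CRRU26} P. D. Carrasco, F. Rodriguez Hertz, J. Rodriguez Hertz and R. Ures, Entropy and semiconjugacy on surfaces, arXiv:2609.03390.

\bibitem{dC05} A. de Carvalho, Extensions, quotients and generalized pseudo-Anosov maps, \emph{Proc. Sympos. Pure Math.} 73 (2005).

\bibitem{dCP03} A. de Carvalho and M. Paternain, Monotone quotients of surface diffeomorphisms, \emph{Math. Res. Lett.} 10 (2003).

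\bibitem{CLP22} V. Climenhaga, S. Luzzatto and Y. Pesin, SRB measures and Young towers for surface diffeomorphisms, \emph{Ann. Henri Poincar\'e} 23 (2022).

\bibitem{CGLT26} S. Crovisier, A. Garc\'ia-Sassi, Y. Lima and F. Tal, Measures of maximal entropy for monotone factors of smooth surface diffeomorphisms, arXiv:2611.07236.

\bibitem{Kat80} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, \emph{Publ. Math. IH\'ES} 51 (1980).

\bibitem{Koz98} O. Kozlovski, An integral formula for topological entropy of $C^\infty$ maps, \emph{Ergodic Theory Dynam. Systems} 18 (1998).

\bibitem{LeY85} F. Ledrappier and L.-S. Young, The metric entropy of diffeomorphisms, Part I, \emph{Ann. of Math.} 122 (1985).

\bibitem{LuY24} C. Luo and D. Yang, Ergodic measures with large entropy have long unstable manifolds for $C^\infty$ surface diffeomorphisms, arXiv preprint, 2024.

\bibitem{Mar70} G. Margulis, Certain measures associated with U-flows on compact manifolds, \emph{Funct. Anal. Appl.} 4 (1970).

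\bibitem{MT88} J. Milnor and W. Thurston, On iterated maps of the interval, \emph{Lecture Notes in Math.} 1342, Springer, 1988.

\bibitem{New89} S. Newhouse, Continuity properties of entropy, \emph{Ann. of Math.} 129 (1989).

\bibitem{Oba21} D. Obata, Uniqueness of the measure of maximal entropy for the standard map, \emph{Comment. Math. Helv.} 96 (2021).

\bibitem{Par66} W. Parry, Symbolic dynamics and transformations of the unit interval, \emph{Trans. Amer. Math. Soc.} 122 (1966).

\bibitem{RS38} J. H. Roberts and N. E. Steenrod, Monotone transformations of two-dimensional manifolds, \emph{Ann. of Math.} 39 (1938).

\bibitem{Thu88} W. Thurston, On the geometry and dynamics of diffeomorphisms of surfaces, \emph{Bull. Amer. Math. Soc.} 19 (1988).

\bibitem{Yom87} Y. Yomdin, Volume growth and entropy, \emph{Israel J. Math.} 57 (1987).

\end{thebibliography}

\end{document}
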